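\documentclass[a4paper,11pt,leqno]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{Claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{que}[theorem]{Question}

\newcommand{\A}{\mathbb{A}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Pw}{\mathcal{P}}
\newcommand{\ITP}{\mathsf{ITP}}
\newcommand{\ZFC}{\mathsf{ZFC}}
\newcommand{\SCH}{\mathsf{SCH}}
\newcommand{\Col}{\mathrm{Col}}
\DeclareMathOperator{\cf}{cf}
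\DeclareMathOperator{\dom}{dom}
\newcommand{\rest}{\mathord{\upharpoonright}}
\newcommand{\sub}{\subseteq}
\newcommand{\set}[2]{\{#1\mid #2\}}
\newcommand{\seq}[2]{\langle #1\mid #2\rangle}

\begin{document}

\begin{center}
{\large EASTON'S THEOREM FOR THE SUPER TREE PROPERTY\\
AT ALL SUCCESSOR CARDINALS\par}
\medskip
{\footnotesize Claude. Autonomous unpublished manuscript}
\end{center}

\begin{quote}
{\bf Abstract.} From an inaccessible limit of supercompact cardinals, we realize an arbitrary Easton function as the continuum function on all regular cardinals, in a model where for every infinite cardinal $\mu$ the super tree property holds at $\mu^+$ if and only if $\mu^{<\mu}>\mu$. By Specker's theorem, even the ordinary tree property must fail at all the remaining successors. We can also make the tree property fail at any further prescribed set of successors of regular cardinals. From $\omega$ many supercompact cardinals we obtain the same result up to and including $\aleph_{\omega+1}$, with no upper bound on the values $2^{\aleph_n}$.
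\end{quote}

\emph{MSC}: 03E35; 03E55; 03E05

\emph{Keywords}: Easton's theorem; Tree property; Super tree property; Large cardinals

\tableofcontents

\section{Introduction}

Easton \cite{Easton} proved that monotonicity and K\"onig's inequality are the only restrictions which $\ZFC$ places on the function $\mu\mapsto 2^\mu$ on regular cardinals. The tree property brings in one more restriction: by Specker \cite{Specker}, if $\mu^{<\mu}=\mu$, then there is a special $\mu^+$-Aronszajn tree. In this paper we ask whether every Easton function can be realized together with the tree property at all successor cardinals to which Specker's theorem does not apply.

Unger \cite{UngerFrag} showed that the tree property at $\aleph_2$ allows the continuum to be arbitrarily large, and Honzik and Stejskalov\'a \cite{HoSt} treated the cardinals $\aleph_{2n}$ simultaneously. The closest earlier result is due to Stejskalov\'a \cite{St}. Building on Cummings and Foreman \cite{CF}, she used infinitely many supercompact cardinals to obtain the tree property at every $\aleph_{n+2}$ together with $2^{\aleph_n}=\aleph_{e(n)}$, for any non-decreasing $e:\omega\to\omega$ with $e(n)\ge n+2$. In her theorem both the arguments and the values of the continuum function lie below $\aleph_\omega$.

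Longer intervals are known for particular continuum functions. Neeman \cite{Neeman} reached $\aleph_{\omega+1}$, Unger \cite{UngerBelow} covered the regular cardinals in $[\aleph_2,\aleph_{\omega\cdot2})$, and Cummings, Hayut, Magidor, Neeman, Sinapova and Unger \cite{six} reached $\aleph_{\omega^2+3}$ with $\aleph_{\omega^2}$ strong limit. There are parallel results for the super tree property $\ITP$, which is related to supercompactness as the tree property is to weak compactness. Fontanella \cite{Font} and Unger \cite{UngerCF} verified it at every $\aleph_{n+2}$ in the Cummings--Foreman model, and Hachtman and Sinapova \cite{HaSi} forced it at $\aleph_{\omega+1}$. Extending a theorem of Golshani and Hayut \cite{GH}, Adkisson \cite{Adk} recently forced it on any countable initial segment of the successors of singular cardinals.

We answer the question affirmatively, for the super tree property and with no bound on the arguments or on the values of the Easton function. Any Easton function on all regular cardinals is realized in a model in which
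\begin{equation}\label{eq:main}
\ITP(\mu^+)\iff \mu^{<\mu}>\mu\qquad\text{for every infinite cardinal }\mu.
\end{equation}
See Theorem \ref{Th:main} and Corollary \ref{Cor:global} for the exact statements. Under the large cardinal hypothesis of \cite{St}, we strengthen the main theorem of that paper in three ways: the values $2^{\aleph_n}$ may exceed $\aleph_\omega$, the tree property is replaced by $\ITP$, and $\aleph_{\omega+1}$ is included (Corollary \ref{Cor:local}).

One cannot replace $\ITP$ in (\ref{eq:main}) by the stronger guessing model property. Lambie-Hanson and Stejskalov\'a \cite{LHS} proved that this property makes $2^{\aleph_1}$ as small as possible relative to $2^{\aleph_0}$. Let us also note what we do not prove. As in Easton's theorem, we do not prescribe the continuum function at singular cardinals, and $2^\nu=\nu^+$ holds in our model at every singular strong limit $\nu$. So the tree property fails at $\nu^{++}$ for such $\nu$, and our theorem does not include the result of \cite{six}.

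\subsection{An outline of the argument}

We use a single forcing to collapse cardinals and to enlarge powersets. For each future regular cardinal $\theta$ it adds $F(\theta)$ many functions with domain $\theta$, where $F$ is the given Easton function. Each of them is a Cohen function or a collapsing function over a small inner model, which is generated by some of the functions added at smaller cardinals. We call the set of their indices the \emph{memory}. Collapses computed in inner models go back to Mitchell \cite{Mitchell}, Cohen forcings taken from inner models are used in \cite{Abraham,CF,St}, and iterations with restricted memory appear for instance in Shelah \cite{Shelah}. As in Abraham's analysis of Mitchell forcing \cite{Abraham}, our forcing is a projection of a product of term forcings. This product is an Easton product of collapses, which makes the cardinal arithmetic easy.

To lift an embedding with critical point $\kappa=\mu^+$ we follow \cite{Abraham,CF} and build a master condition from a generic for the term forcing above $\kappa$. The main difficulty is to show that this term generic adds no branches. If $F(\theta)$ is large for a small $\theta$, then collapses far above $\kappa$ depend on many Cohen subsets of $\theta$, and the quotient which adds the term generic has no apparent closure. We therefore arrange that whenever a function above $\kappa$ remembers a Cohen subset of $\theta$, it also remembers a function on $\mu$ which in turn remembers that subset. With the help of these functions on $\mu$ we write the final model as an intersection of two larger models (Lemma \ref{L:intersection}). One of them is the term extension, and the other is reached by a branch lemma for closed forcing.

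At successors of singular cardinals we first argue in the Easton product, and then return to the final model by the same intersection lemma. The use of two embeddings comes from Magidor and Shelah \cite{MS}, and the use of a small family of branches to find an ineffable one comes from \cite{HaSi}. A diagonalization (Lemma \ref{L:diag}) removes the need for the special choice of $\aleph_1$ which is made in \cite{Neeman,HaSi,GH,Adk}.

Section \ref{sec:prelim} contains the branch lemmas and the facts about Easton products. In Section \ref{sec:main} we define the forcing and prove the theorem. Section \ref{sec:open} lists some questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some facts about forcing and supercompactness}

Forcing notions are preorders. A forcing is \emph{$\delta$-closed} if decreasing sequences of length $<\delta$ have lower bounds, and \emph{$\delta$-distributive} if it adds no sequences of ordinals of length $<\delta$. Whenever we choose a generic filter, we pass to a generic extension if necessary.

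\begin{fact}[Easton]\label{F:Easton}
Let $\delta$ be regular and uncountable, let $\A$ be $\delta$-cc and let $\Q$ be $\delta$-closed.
\begin{enumerate}
\item[(i)] $\Q$ forces that $\A$ is $\delta$-cc, and $\A$ forces that $\Q$ is $\delta$-distributive.
\item[(ii)] If $a\in\A$ forces that $\dot O$ is dense open in $\Q$, then $\set{q}{a\Vdash q\in\dot O}$ is dense in $\Q$.
\end{enumerate}
\end{fact}

Item (ii) is the main step in the usual proof of (i): one descends through $\Q$ while building a maximal antichain below $a$. See \cite[Lemma 15.19]{Jech}.

\begin{fact}\label{F:mutual}
Let $W\sub W'$ be transitive models of $\ZFC$, let $\Q\in W$, and let $Q$ be $\Q$-generic over $W'$. Then every set of ordinals in $W[Q]\cap W'$ belongs to $W$.
\end{fact}

Indeed, if $\dot b\in W$ and $q$ forces $\dot b=\check b$ over $W'$, then $b=\set{\xi}{q\Vdash\xi\in\dot b}$.

\begin{fact}[{see \cite[Section 14]{Cummings}}]\label{F:absorb}
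Let $\mu$ be regular and $\Lambda=\Lambda^{<\mu}\ge\mu$. If $\UU$ is separative, $\mu$-closed and of size at most $\Lambda$, then $\UU\times\Col(\mu,\Lambda)$ is forcing equivalent to $\Col(\mu,\Lambda)$.
\end{fact}

\begin{fact}\label{F:sc}
Let $\kappa$ be supercompact.
\begin{enumerate}
\item[(i)] \emph{(Solovay \cite{Solovay})} $\lambda^{<\kappa}=\lambda$ for every cardinal $\lambda$ with $\cf\lambda\ge\kappa$.
\item[(ii)] \emph{(Laver \cite{Laver})} There is $h:\kappa\to\kappa$ with $h(\xi)\ge\xi$ for all $\xi$, such that for every cardinal $\Lambda\ge\kappa$ there is $j:V\to M$ with critical point $\kappa$, $j(\kappa)>\Lambda$, ${}^\Lambda M\sub M$ and $j(h)(\kappa)=\Lambda$.
\end{enumerate}
\end{fact}

\subsection{Lists, trees and forcing}

\begin{definition}[{see \cite{Weiss}}]
Let $\kappa$ be regular and uncountable and let $\lambda\ge\kappa$. A \emph{list} is a sequence $d=\seq{d_z}{z\in\Pw_\kappa(\lambda)}$ with $d_z\sub z$. Its \emph{levels} are the sets $L_x=\set{d_z\cap x}{z\supseteq x}$, and it is \emph{thin} if $|L_x|<\kappa$ for club many $x$. A set $b\sub\lambda$ is an \emph{ineffable branch} if $\set{z}{d_z=b\cap z}$ is stationary. $\ITP(\kappa)$ says that for all $\lambda\ge\kappa$, every thin list has an ineffable branch.
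\end{definition}

$\ITP(\kappa)$ implies the tree property at $\kappa$. Every club in $\Pw_\kappa(\lambda)$ contains the set of all $z$ closed under some $f:[\lambda]^{<\omega}\to\Pw_\kappa(\lambda)$. Take such an $f$ for the club witnessing thinness, and replace $d_z$ by $d_{\bar z}\cap z$, where $\bar z$ is the closure of $z$ under $f$. This does not change $d$ on a club, and it makes \emph{all} levels smaller than $\kappa$. We always assume that this has been done.

A \emph{$(\kappa,\lambda)$-tree} is a sequence $L=\seq{L_x}{x\in D}$ such that $D$ is cofinal in $\Pw_\kappa(\lambda)$, each $L_x$ is a family of fewer than $\kappa$ subsets of $x$, and $t\cap x\in L_x$ whenever $x\sub z$ are in $D$ and $t\in L_z$. A \emph{branch} of $L$ is a set $b\sub\lambda$ with $b\cap x\in L_x$ for all $x\in D$. A forcing \emph{adds no $\kappa$-branches} if it adds no new branch to any $(\kappa,\lambda)$-tree of the model over which we force.

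\begin{fact}[{Unger \cite[Lemma 2.4]{UngerSucc}}]\label{F:square}
If $\Q\times\Q$ is $\kappa$-cc, then $\Q$ adds no new set of ordinals all of whose intersections with ground model sets of size $<\kappa$ are in the ground model. In particular, $\Q$ adds no $\kappa$-branches.
\end{fact}

\begin{lemma}\label{L:wide}
Suppose $q$ forces that $\dot b$ is a new branch of a $(\kappa,\lambda)$-tree $\seq{L_x}{x\in D}$, and let $\chi<\kappa$ be an infinite cardinal. Then there are $x\in D$ and $\chi$ many extensions of $q$ which force distinct values for $\dot b\cap x$. In particular, a $\delta$-cc forcing with $\delta<\kappa$ adds no $\kappa$-branches.
\end{lemma}

\begin{proof}
Call $t$ \emph{possible at $x$} if some extension of $q$ forces $\dot b\cap x=t$. As $\dot b$ is new and the levels have size $<\kappa$, there is an increasing sequence $\seq{x_\eta}{\eta\le\chi}$ in $D$ such that each value possible at $x_\eta$ has two distinct extensions possible at $x_{\eta+1}$. Fix $t$ possible at $x_\chi$. For each $\eta<\chi$ there is $t_\eta$ possible at $x_\chi$ which agrees with $t$ on $x_\eta$ but not on $x_{\eta+1}$. The sets $t_\eta$ are distinct.
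\end{proof}

For a regular $\delta$ and a singular $\nu$ we shall use the hypothesis
\begin{equation}\label{eq:sing}
\cf\nu<\delta<\nu\quad\text{and}\quad\chi^{<\delta}<\nu\text{ for all }\chi<\nu .
\end{equation}

\begin{lemma}\label{L:diag}
Suppose that in a model $V'$, (\ref{eq:sing}) holds, $\tau=\cf\nu$, $\A$ is $\delta$-cc, $\Q$ is $\delta$-closed, and $\seq{\chi_\xi}{\xi<\tau}$ is a sequence of cardinals below $\nu$. Let $A$ be $\A$-generic. Suppose that in $V'[A]$ we assign to each $\xi<\tau$ and $q\in\Q$ a set $\Phi_\xi(q)$ of at most $\chi_\xi$ extensions of $q$.

Then there is $\Gamma\sub\Q$ of size at most $\nu$ with the following property. If $\seq{O_\xi}{\xi<\tau}\in V'[A]$ is a sequence of open subsets of $\Q$, and $O_\xi\cap\Phi_\xi(q)\ne\emptyset$ for all $\xi<\tau$ and $q\in\Gamma$, then $\bigcap_{\xi<\tau}O_\xi\neq\emptyset$.
\end{lemma}

\begin{proof}
By the chain condition there is in $V'$ an assignment of sets $\Phi'_\xi(q)\supseteq\Phi_\xi(q)$ of size at most $\chi_\xi+\delta$. Using (\ref{eq:sing}), build in $V'$ an increasing sequence $\seq{\Gamma_\xi}{\xi<\tau}$ of non-empty subsets of $\Q$ of size $<\nu$, such that $\Gamma_\xi$ is closed under $\Phi'_\xi$ and is $\delta$-closed as a suborder. Let $\Gamma$ be their union.

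Let $\seq{O_\xi}{\xi<\tau}$ be as in the statement. Then $O_\xi\cap\Gamma_\xi$ is dense open in $\Gamma_\xi$ for every $\xi$. Fix $a\in A$ which forces this. By Fact \ref{F:Easton}(ii) applied to $\Gamma_\xi$, the set $O'_\xi=\set{q\in\Gamma_\xi}{a\Vdash q\in\dot O_\xi}$ is dense in $\Gamma_\xi$. In $V'$ choose a decreasing sequence of conditions $q_\xi\in O'_\xi$. This is possible because at stage $\xi$ the earlier conditions lie in $\Gamma_\xi$ and have a lower bound there. Any lower bound of the whole sequence is in every $O_\xi$.
\end{proof}

Case (a) of the next lemma is Unger's form of Silver's branch lemma \cite{UngerFrag,UngerCF}. Case (b) is a version of a lemma of Magidor and Shelah \cite{MS} in which $\A$ need not be small.

\begin{lemma}\label{L:branch}
Suppose that in a model $V'$, $\delta<\kappa$ are regular and uncountable, $\A$ is $\delta$-cc, $\Q$ is $\delta$-closed, and one of the following holds:
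\begin{enumerate}
\item[(a)] $2^\theta\ge\kappa$ for some $\theta<\delta$;
\item[(b)] $\kappa=\nu^+$ and (\ref{eq:sing}) holds.
\end{enumerate}
If $A$ is $\A$-generic, then $\Q$ adds no $\kappa$-branches over $V'[A]$.
\end{lemma}

\begin{proof}
Otherwise, working below a condition, we may assume that $\A\times\Q$ forces that $\dot b$ is a branch of a tree $L\in V'[A]$ and that $\dot b\notin V'[A]$.

(a) Take the least $\theta$, so that $2^{<\theta}<\kappa$. In $V'[A]$, the pairs of conditions which decide some statement $\xi\in\dot b$ in opposite ways form a dense open subset of $\Q\times\Q$. By Fact \ref{F:Easton}(ii) we can build in $V'$ conditions $q_s$ for $s\in{}^{\le\theta}2$, decreasing along branches, such that each pair $(q_{s^\frown0},q_{s^\frown1})$ is forced to be in this set. In $V'[A]$ choose $x\in D$ which contains a witness $\xi$ for each of these pairs. Extend each $q_s$ with $s\in({}^\theta2)^{V'}$ to decide $\dot b\cap x$. This gives at least $\kappa$ distinct elements of $L_x$, a contradiction.

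(b) Fix in $V'$ a sequence $\seq{\nu_\xi}{\xi<\tau}$ of cardinals in $(\delta,\nu)$ which is cofinal in $\nu$, where $\tau=\cf\nu$. Work in $V'[A]$. By Lemma \ref{L:wide} there are $x(q,\xi)\in D$ and sets $\Phi_\xi(q)$ of $\nu_\xi^+$ many extensions of $q$ which force distinct values for $\dot b\cap x(q,\xi)$. Let $\Gamma$ be given by Lemma \ref{L:diag}, and let $z\in D$ contain $x(q,\xi)$ for all $q\in\Gamma$ and $\xi<\tau$. Write $L_z=\bigcup_{\xi<\tau}L^\xi_z$ with $|L_z^\xi|\le\nu_\xi$, and put
\[O_\xi=\set{q}{q\Vdash\dot b\cap z\notin L^\xi_z}.\]
By counting, $O_\xi$ meets $\Phi_\xi(q)$ for every $q\in\Gamma$. So some condition forces $\dot b\cap z\notin L_z$, a contradiction.
\end{proof}

\subsection{Easton products of collapses}\label{sec:products}

For the rest of the paper fix a non-empty set $S$ of supercompact cardinals which has no largest element and contains none of its limit points. Put $\Omega=\sup S$. We assume that the supercompactness of each $\kappa\in S$ is indestructible under $\kappa$-directed closed forcing. This can always be arranged by an Easton support iteration of Laver preparations in which the preparation for $\kappa$ takes place above $\sup(S\cap\kappa)$; see \cite{Laver,Apter}. If $\Omega$ is inaccessible, the iteration preserves this.

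The class $\CC$ of \emph{future cardinals} consists of $\omega$, the elements of $S$, the limit points of $S$, the successors of the singular limit points of $S$, and all cardinals above $\Omega$. Let $R$ be the set of regular cardinals in $\CC\cap\Omega$. For $\mu\in R$ let $\mu^*$ be the least element of $S$ above $\mu$. Then $\mu^*$ is the successor of $\mu$ in $\CC$, and $S=\set{\mu^*}{\mu\in R}$.

\begin{definition}
Let $X\in V$ be a set of \emph{columns}, where each column $i$ comes with a \emph{height} $\theta_i\in R$ and a non-empty \emph{alphabet} $N_i$ of size $<\theta_i^*$. A \emph{cell} of height $\theta_i$ is a pair $(i,\alpha)$ with $\alpha<\theta_i$. A set of cells is \emph{Easton} if for every regular $\theta$ it has fewer than $\theta$ cells of height $\le\theta$. The \emph{standard product} $\T_X$ consists of all functions $p\in V$ with Easton domain such that $p(i,\alpha)\in N_i$, ordered by reverse inclusion. A \emph{subextension} is a model of $\ZFC$ between $V$ and a generic extension of $V$ by some standard product.
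\end{definition}

We write $X_{<\delta}$ and $X_{\ge\delta}$ for the sets of columns of height $<\delta$ and $\ge\delta$, and we use the same subscripts for generic filters. For $Y\sub X$, $p\rest Y$ is the restriction of $p$ to the cells in the columns from $Y$. Clearly $\T_X\cong\T_Y\times\T_{X\setminus Y}$, and $\T_{X_{\ge\delta}}$ is $\delta$-directed closed for regular $\delta$.

\begin{lemma}\label{L:product}
Let $W$ be a subextension.
\begin{enumerate}
\item[(i)] Let $\delta\in S$. In $W$, every standard product with heights $<\delta$ is $\delta$-cc, and every standard product with heights $\ge\delta$ is $\delta$-distributive.
\item[(ii)] Let $\rho\in R$, or let $\rho=\nu^+$ for a singular limit point $\nu$ of $S$. The range of every sequence in $W$ of fewer than $\rho$ elements of $V$ is contained in a set in $V$ of $V$-cardinality $<\rho$.
\item[(iii)] The elements of $\CC$ are cardinals in $W$, and the regular ones remain regular.
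\end{enumerate}
\end{lemma}

\begin{proof}
The statements pass to inner models (for distributivity use Fact \ref{F:mutual}). So assume that $W=V[T]$, where $T$ is $\T_X$-generic.

(i) Let $\delta=\mu^*$. In a standard product with heights $<\delta$, the conditions have size $<\mu$ and the alphabets have size $<\delta$. As $\delta$ is inaccessible, the $\Delta$-system lemma shows that the product is $\delta$-cc in $V$. The same holds for its product with $\T_{X_{<\delta}}$. Both assertions now follow from Fact \ref{F:Easton}(i), since $V[T]=V[T_{\ge\delta}][T_{<\delta}]$.

(ii) If $\rho\in S$, the sequence lies in the $\rho$-cc extension $V[T_{<\rho}]$. This also settles the case of a regular limit point of $S$. Given a sequence of singular length $\nu$, cover $\cf\nu$ many initial segments, cofinal in length, by sets in $V$ of size $<\nu$. Then cover the family of these sets by a family in $V$ of fewer than $\nu$ sets of size $<\nu$, and take its union.

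(iii) If $\Omega$ is regular, then it is inaccessible and $\T_X$ is $\Omega^+$-cc by the $\Delta$-system lemma. If $\Omega$ is singular, then $2^\Omega=\Omega^+$ by Fact \ref{F:sc}(i), and $\T_X$ is $\Omega^{++}$-cc. The remaining cardinals are handled by (ii).
\end{proof}

For $\rho$ as in (ii), the set $\Pw_\rho(\lambda)^V$ is cofinal in $\Pw_\rho(\lambda)$ of every subextension. From now on we index all $(\rho,\lambda)$-trees by this set. Then a $(\rho,\lambda)$-tree in a subextension is also one in every larger subextension.

\section{Main theorem}\label{sec:main}

Let $S$, $\Omega$, $\CC$ and $R$ be as in Section \ref{sec:products}. As in \cite{St}, the intended continuum function is specified on the future cardinals. We call $F:R\to\CC$ an \emph{Easton function} if it is non-decreasing and $\cf F(\mu)\ge\mu^*$ for all $\mu\in R$. Let
\[E_F=\set{\mu\in R}{F(\theta)>\mu\text{ for some }\theta\in R\cap\mu}.\]

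\begin{theorem}\label{Th:main}
Let $F$ be an Easton function and let $E\sub E_F$. There is a forcing notion $\PP$ such that if $G$ is $\PP$-generic, then in $V[G]$:
\begin{enumerate}
\item[(i)] The infinite cardinals are exactly the elements of $\CC$, and the regular elements of $\CC$ remain regular.
\item[(ii)] For every $\mu\in R$, $2^\mu=F(\mu)$. Moreover, $\mu^{<\mu}>\mu$ if and only if $\mu\in E_F$.
\item[(iii)] For every $\mu\in R\setminus E$ there is a special $\mu^+$-Aronszajn tree.
\item[(iv)] $\ITP(\mu^+)$ holds for every $\mu\in E$.
\item[(v)] $\ITP(\nu^+)$ holds for every singular cardinal $\nu\le\Omega$.
\end{enumerate}
\end{theorem}

\begin{remark}
By K\"onig's inequality, the continuum function on $R$ in any extension satisfying (i) meets the two requirements on $F$. If this extension also satisfies $\SCH$, then $\mu^{<\mu}=\mu$ for $\mu\in R\setminus E_F$, so by Specker's theorem the requirement $E\sub E_F$ is necessary as well.
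\end{remark}

\begin{Cor}\label{Cor:local}
Suppose there are infinitely many supercompact cardinals. Let $e$ be a non-decreasing function from $\omega$ to the successor ordinals with $e(n)>n$. In some generic extension $2^{\aleph_n}=\aleph_{e(n)}$ for all $n$, $\ITP(\aleph_{n+2})$ holds whenever $e(n)\ge n+2$, and $\ITP(\aleph_{\omega+1})$ holds.
\end{Cor}

\begin{proof}
Take $S$ of order type $\omega$, prepare it, and let $\kappa_\alpha$ be the $\alpha$-th element of $\CC$. Apply the theorem to $F(\kappa_n)=\kappa_{e(n)}$ and $E=E_F$.
\end{proof}

Successor values are assumed here only to simplify the statement. Theorem \ref{Th:main} also allows all limit values of the right cofinality.

\begin{Cor}\label{Cor:global}
Let $\Omega$ be the least inaccessible limit of supercompact cardinals, let $S$ be the set of supercompact cardinals below it, and prepare $S$ as in Section \ref{sec:products}. For every Easton function $F$ with values below $\Omega$ there is a generic extension whose $V_\Omega$ satisfies $\ZFC$, the equation $2^\mu=F(\mu)$ for all regular $\mu$, and (\ref{eq:main}). Every regular uncountable cardinal of this model is a successor.
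\end{Cor}

\begin{proof}
Apply the theorem with $E=E_F$. By (i) and (ii), $\Omega$ remains inaccessible. All limit points of $S$ below $\Omega$ are singular by the choice of $\Omega$. Since $\nu^{<\nu}>\nu$ for singular $\nu$, (\ref{eq:main}) follows from (ii)--(v).
\end{proof}

\subsection{The forcing}

For $\theta\in R$ fix a function $h_\theta:\theta^*\to\theta^*$ as in Fact \ref{F:sc}(ii). Our set of columns is
\[I=\set{(\theta,\xi)}{\theta\in R,\ \xi<F(\theta)}.\]
The column $i=(\theta,\xi)$ has height $\theta_i=\theta$. It is \emph{collapsing} if $\xi$ is a limit ordinal and $\theta<\xi<\theta^*$. Put $\gamma_i=h_\theta(\xi)$ if $i$ is collapsing, and $\gamma_i=\theta$ otherwise. The \emph{memory} of $i$ is
\[m_i=\set{(\theta',\xi')\in I}{\theta'<\theta,\ \xi'\in o_i},\]
where
\[o_i=\begin{cases}
\theta\cup\{\xi\}&\text{if }\xi\ge\theta^*,\\
\theta&\text{if $i$ is collapsing and }\theta\notin E,\\
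\max(\theta,\xi)&\text{otherwise.}
\end{cases}\]
A set $X\sub I$ is \emph{closed} if $m_i\sub X$ for all $i\in X$.

\begin{lemma}\label{L:memory}
Let $i\in I$ and $\mu\in R$.
\begin{enumerate}
\item[(i)] $m_i$ is closed and $|m_i|<\theta_i^*$.
\item[(ii)] If $\theta_i>\mu$, then $m_i$ contains all $(\theta,\xi)\in I$ with $\theta\le\mu$ and $\xi<\mu^*$.
\item[(iii)] For each column $k$ of height $<\mu$ there is a non-collapsing column $\bar k$ of height $\mu$ such that $k\in m_{\bar k}$, and every column of height $>\mu$ which has $k$ in its memory also has $\bar k$ in its memory.
\end{enumerate}
\end{lemma}

\begin{proof}
If $k=(\theta,\xi)\in m_i$, then $o_k\sub\theta^*\cup\{\xi\}\sub\theta_i\cup\{\xi\}\sub o_i$. This gives (i). Item (ii) holds since $\mu^*\le\theta_i\sub o_i$. For (iii), let $k=(\theta,\xi)$. If $\xi<\mu^*$, take $\bar k=(\mu,\xi+1)$ and use (ii). Otherwise take $\bar k=(\mu,\xi)$, which is in $I$ because $F$ is non-decreasing.
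\end{proof}

\begin{definition}
We define alphabets $N_i$, and forcings $\PP_X$ for closed $X$, by recursion on heights. The set $N_i$ consists of $\PP_{m_i}$-names for ordinals below $\gamma_i$, with exactly one name from each class of names which are forced to be equal. The conditions of $\PP_X$ are those of $\T_X$, and $q\le p$ if $\dom p\sub\dom q$ and
\[q\rest m_i\Vdash_{\PP_{m_i}}q(i,\alpha)=p(i,\alpha)\quad\text{for all }(i,\alpha)\in\dom p.\]
Finally, $\PP=\PP_I$.
\end{definition}

Inductively $|N_i|<\theta_i^*$, because $\theta_i^*$ is inaccessible. So $\T_I$ is a standard product. If $i=(\theta,\xi)$ and $\xi\ge\theta^*$, then $|m_i|\le\theta$ and $\gamma_i=\theta$, and therefore
\begin{equation}\label{eq:small}
|N_i|\le2^{2^\theta}.
\end{equation}

Suppose $Y\sub X$ are closed, $p\in\PP_X$, and $r\le p\rest Y$ in $\PP_Y$. Then $r\cup p\rest(X\setminus Y)$ extends both $r$ and $p$. Hence $\PP_Y$ is a complete suborder of $\PP_X$. We write $\Vdash$ for the forcing relation of $\PP$, and we put $G_X=G\cap\PP_X$ and $G_{<\delta}=G_{I_{<\delta}}$. The \emph{generic function} $g$ is defined on all cells by $g(c)=p(c)^G$, where $p\in G$ is any condition with $c\in\dom p$.

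All term forcings which we need are obtained by putting another order on the same conditions. A \emph{reduction} is a sequence $y=\seq{y_i}{i\in I}$ such that $y_i\sub m_i$, and $y_k\sub y_i$ whenever $k\in y_i$. Let $q\le_yp$ if $\dom p\sub\dom q$ and
\[q\rest y_i\Vdash q(i,\alpha)=p(i,\alpha)\quad\text{for all }(i,\alpha)\in\dom p.\]
If $q\le_yp$, then $q\le p$ and $q\rest y_i\le_yp\rest y_i$ for all $i$. It follows that $\le_y$ is transitive. The reduction $y_i=m_i$ gives $\PP$, and the reduction $y_i=\emptyset$ gives $\T_I$.

If $H$ is $\le_y$-generic and $\sigma,\sigma'\in N_i$, write $\sigma\sim_H\sigma'$ if $q\rest y_i\Vdash\sigma=\sigma'$ for some $q\in H$. For each column this is an equivalence relation.

\begin{lemma}\label{L:orders}
Let $y$ be a reduction.
\begin{enumerate}
\item[(i)] If $q\le_yp$, then $q$ is $\le_y$-equivalent to the condition $q'\supseteq p$ obtained by overwriting $q$ with $p$ on $\dom p$. Consequently, if $y'$ is a reduction with $y'_i\sub y_i$ for all $i$, the identity is a projection from $\le_{y'}$ to $\le_y$.
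\item[(ii)] Let $H$ be $\le_y$-generic, $p\in H$, and let $p'$ be a condition with $\dom p'\sub\dom p$. Then $p'\in H$ if and only if $p'(c)\sim_Hp(c)$ for all $c\in\dom p'$. In particular, a condition $p'$ is in $G$ if and only if $p'(c)^G=g(c)$ for all $c\in\dom p'$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) We show by induction on the height of $i$ that both $q\rest y_i$ and $q'\rest y_i$ force $q(i,\alpha)=q'(i,\alpha)$ for all $(i,\alpha)\in\dom q$. The first one does because $q\le_yp$. By the induction hypothesis the two restrictions are $\le_y$-equivalent, hence equivalent in $\PP$, so the second one does too. For the last assertion, note that $\le_{y'}$ is contained in $\le_y$ and that $q'\le_{y'}p$.

(ii) The implication from left to right follows by taking a common extension in $H$. For the converse, we first show that if $q$ forces in $\le_y$ that $\sigma\sim_{\dot H}\sigma'$, where $\sigma,\sigma'\in N_i$, then $q\rest y_i\Vdash\sigma=\sigma'$. Otherwise, by (i), some $r\supseteq q\rest y_i$ forces $\sigma\ne\sigma'$. By the assumption on $q$ and by (i), there is $q'\supseteq q\cup(r\rest y_i)$ with $q'\rest y_i\Vdash\sigma=\sigma'$. Then $r\cup(q'\rest y_i)$ is a condition which forces both statements, a contradiction.

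Now take $q\le_yp$ in $H$ which forces $p'(c)\sim_{\dot H}p(c)$ for all $c\in\dom p'$. By the previous paragraph $q\le_yp'$.
\end{proof}

By (i), the extension by any $\le_y$ is a subextension, so Lemma \ref{L:product} applies to it.

Suppose now that $K$ is closed, and that $X\sub I$ satisfies $K\sub m_i$ for all $i\in X$. In $V[G_K]$ write $\sigma\sim_K\sigma'$ if some element of $G_K$ forces $\sigma=\sigma'$. Let $\T^K_X$ be the set $\T_X$ with the following order: $q$ extends $p$ if $\dom p\sub\dom q$ and $q(c)\sim_Kp(c)$ for all $c\in\dom p$. This preorder is separative. If $p,q\in V$ are $\sim_K$-equivalent on all their common cells, then a single element of $G_K$ witnesses this, namely any element which forces it in $\PP_K$.

Let $Y\supseteq K$ be closed, and let $Y$, $X$ and $X'$ be pairwise disjoint. Put $y_i=m_i$ on $Y$, $y_i=K$ on $X$, and $y_i=\emptyset$ elsewhere. On the columns from $Y\cup X\cup X'$, the order $\le_y$ is then a dense part of
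\begin{equation}\label{eq:factor}
\PP_Y*(\T^K_X\times\T_{X'}).
\end{equation}

\begin{lemma}\label{L:mix}
Let $K$ and $X$ be as above. The following hold in $V[G_K]$.
\begin{enumerate}
\item[(i)] Let $\Delta\in V$ be an Easton set of cells in columns from $X$, and let $w$ be a function on $\Delta$ with $w(i,\alpha)\in N_i$. Then there is $u\in\T_X$ with domain $\Delta$ such that $u(c)\sim_Kw(c)$ for all $c\in\Delta$.
\item[(ii)] If $\rho\in R$ and all heights in $X$ are $\ge\rho$, then $\T^K_X$ is $\rho$-closed.
\item[(iii)] If $m_i=K$, then $\T^K_{\{i\}}$ is forcing equivalent to $\Col(\theta_i,\gamma_i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $\dot w$ be a $\PP_K$-name for $w$ which is forced to be such a function. Let $u(i,\alpha)\in N_i$ name the ordinal obtained by first evaluating $\dot w(i,\alpha)$ by $G_K$, and then evaluating the result by $G_{m_i}$. A condition in $G_K$ which decides $\dot w(c)$ forces $u(c)=w(c)$.

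(ii) By Lemma \ref{L:product}(ii), the domains of a decreasing sequence of length $<\rho$ belong to a family in $V$ of fewer than $\rho$ Easton sets of cells in columns from $X$. The union $\Delta$ of this family is Easton. Let $w(c)$ be the first value which the sequence assigns to $c$, and an arbitrary value if there is none. Now (i) gives a lower bound.

(iii) Here $\sigma\sim_K\sigma'$ means $\sigma^{G_K}=\sigma'^{G_K}$. By (i), evaluation by $G_K$ is a dense embedding.
\end{proof}

\subsection{Cardinals and the continuum function}

\begin{lemma}\label{L:sequence}
For $\delta\in S$, every sequence of ordinals of length $<\delta$ in $V[G]$ belongs to $V[G_{<\delta}]$.
\end{lemma}

\begin{proof}
By Lemma \ref{L:orders}(i), $\PP$ is a projection of $\PP_{I_{<\delta}}\times\T_{I_{\ge\delta}}$. The first factor is $\delta$-cc, as it is a projection of $\T_{I_{<\delta}}$, and the second is $\delta$-closed. Apply Fact \ref{F:Easton}(i).
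\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}(i)--(iii)]
(i) The elements of $\CC$ are preserved by Lemma \ref{L:product}(iii). If $i=(\mu,\xi)$ is collapsing, then by density $\alpha\mapsto g(i,\alpha)$ maps $\mu$ onto $\gamma_i\ge\xi$. So all cardinals between $\mu$ and $\mu^*$ are collapsed.

(ii) By density, the sets $\set{\alpha<\mu}{g(i,\alpha)=0}$ are distinct for the $F(\mu)$ many columns $i$ of height $\mu$. On the other hand, $F(\mu)^{<\mu^*}=F(\mu)$ in $V$ by Fact \ref{F:sc}(i). So $\PP_{I_{<\mu^*}}$ is a $\mu^*$-cc forcing of size $F(\mu)$, and it has $F(\mu)$ many nice names for subsets of $\mu$. By Lemma \ref{L:sequence}, $2^\mu=F(\mu)$ in $V[G]$.

It follows that $\mu^{<\mu}>\mu$ for $\mu\in E_F$. It also follows that $\mu^{<\mu}=\mu$ for $\mu\in R\setminus E_F$, unless $\mu=\nu^+$ with $\nu$ singular. In this last case $2^{<\nu}\le\mu$, so $2^\nu\le\mu^\tau$, where $\tau=\cf^V\nu$. Choose $\delta\in S$ between $\tau$ and $\nu$. Every $\tau$-sequence in $\mu$ takes its values in a set from $\Pw_\delta(\mu)^V$, and by Fact \ref{F:sc}(i) there are $\mu$ such sets. Hence $\mu^\tau\le\mu\cdot2^\delta=\mu$.

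(iii) Let $X$ be the set of collapsing columns of height $\mu$. As $\mu\notin E$, they all have the same memory $K$, and $\PP_{K\cup X}$ is equivalent to $\PP_K*\T^K_X$. By Lemma \ref{L:mix}, the second step is $\mu$-closed and adds generics for $\Col(\mu,\gamma)$ for unboundedly many $\gamma<\mu^*$. Thus $\mu^{<\mu}=\mu$ and $\mu^+=\mu^*$ hold in $V[G_{K\cup X}]$. By Specker's theorem this model contains a special $\mu^+$-Aronszajn tree. The tree remains one in $V[G]$, since $\mu^*$ is preserved.
\end{proof}

\subsection{Returning from a term extension}\label{sec:return}

Fix $\mu\in R$ and $\delta\in S$ with $\delta\le\mu$, and put $\kappa=\mu^*$. We call the columns of height $<\kappa$ \emph{lower} and the others \emph{upper}, and we use the same words for conditions supported on them. Let $K$ be either empty or equal to
\[K_\mu=\set{(\theta,\xi)\in I}{\theta<\mu,\ \xi<\kappa}.\]
In both cases $K$ is closed and is contained in the memory of every upper column. Put $Z=I_{<\delta}\setminus K$. We consider three reductions, whose values $y_i$ are given by the following table.
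\[
\begin{array}{c|ccc}
 & i\in K & i\text{ lower, }i\notin K & i\text{ upper}\\ \hline
\le_1 & m_i & m_i & K\\
\le_2 & m_i & \emptyset & m_i\setminus Z\\
\le_3 & m_i & \emptyset & K
\end{array}
\]
Let $H_3$ be a $\le_3$-generic filter which projects to $G$. It projects to generic filters $H_1$ for $\le_1$ and $H_2$ for $\le_2$. Put $W_\ell=V[H_\ell]$, so that $W_1$ and $W_2$ lie between $V[G]$ and $W_3$. Let $\UU=\T^K_{I_{\ge\kappa}}$, which is $\kappa$-closed in $V[G_K]$. By (\ref{eq:factor}),
\begin{equation}\label{eq:models}
W_1=V[G_{<\kappa}][U]\quad\text{and}\quad W_3=V[G_K][U][T'],
\end{equation}
where $U$ is generic for $\UU$ and $T'$ is generic for $\T_{I_{<\kappa}\setminus K}$. Our goal is to show that there are no new branches in $W_1$.

\begin{lemma}\label{L:closedquotient}
There is a model $V'$ with $V[G_K]\sub V'\sub W_2$ such that:
\begin{enumerate}
\item[(i)] $V'$ and $V[G_K]$ have the same sequences of ordinals of length $<\delta$;
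\item[(ii)] $W_2$ is a $\delta$-cc extension of $V'$;
\item[(iii)] $W_3$ is an extension of $W_2$ by a forcing which belongs to $V'$ and is $\delta$-closed there.
\end{enumerate}
\end{lemma}

\begin{proof}
Each of $\le_2$ and $\le_3$ is the product of $\T_Z$ with its restriction to $I\setminus Z$. Let $V'\sub V''$ be the extensions of $V$ by the restrictions of $H_2$ and $H_3$ to $I\setminus Z$. Then $V''=V[G_K][U][T'_{\ge\delta}]$. Items (i) and (ii) follow from the closure of $\UU$ and Lemma \ref{L:product}(i).

The orders $\le_2$ and $\le_3$ agree on lower conditions. So $V''$ is the extension of $V'$ by the quotient $\mathbb{S}=\UU\cap H_2$, ordered as in $\UU$. By the product decomposition, $W_3$ is an $\mathbb{S}$-generic extension of $W_2$.

Let $\seq{u_\eta}{\eta<\beta}\in V'$ be decreasing in $\mathbb{S}$, with $\beta<\delta$. By (i) this sequence is in $V[G_K]$. As in Lemma \ref{L:mix}(ii), its domains are contained in one Easton set from $V$. So there is an upper condition $v\in H_2$ whose domain contains them all. For $c\in\dom v$, let $w(c)=u_\eta(c)$ for the first $\eta$ with $c\in\dom u_\eta$, and let $w(c)=v(c)$ if there is no such $\eta$. Let $u$ be obtained from $w$ by Lemma \ref{L:mix}(i). Then $u$ is a lower bound of the sequence in $\UU$. For every $c$ we have $u(c)\sim_Kw(c)\sim_{H_2}v(c)$. On upper columns $\sim_K$ implies $\sim_{H_2}$, because $K\sub m_i\setminus Z$. Hence $u\in H_2$ by Lemma \ref{L:orders}(ii).
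\end{proof}

The next lemma is the reason for our choice of memories.

\begin{lemma}\label{L:intersection}
Every set of ordinals in $W_1\cap W_2$ belongs to $V[G]$.
\end{lemma}

\begin{proof}
Let $b$ be such a set. Fix a $\le_1$-name $\dot b_1$ and a $\le_2$-name $\dot b_2$ for $b$, and $p_0\in H_3$ which forces in $\le_3$ that they are equal. Let $p\supseteq p_0$. Since the identity maps are projections, $p$ forces $\xi\in\dot b_1$ in $\le_1$ if and only if $p$ forces $\xi\in\dot b_2$ in $\le_2$. If this happens, we say that $p$ \emph{accepts} $\xi$. We define \emph{rejects} in the same way with $\notin$. Among conditions which contain $p_0$, both properties are inherited by $\le_1$-extensions and by $\le_2$-extensions.

We show that a condition which accepts $\xi$ is never $\PP$-compatible with one which rejects $\xi$. This suffices. Indeed, every $\xi$ is accepted or rejected by an element of $H_3\sub G$, so $b$ is then the set of all $\xi$ accepted by some element of $G$.

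Suppose $p$ accepts $\xi$, $p'$ rejects $\xi$, and they have a common extension in $\PP$. By overwriting this extension with $p$ and with $p'$, we may assume that $p$ and $p'$ have the same domain and are equivalent in $\PP$. Replacing the lower part of $p'$ by that of $p$ gives a $\le_1$-equivalent condition. So we may assume that
\[p=a\cup u\quad\text{and}\quad p'=a\cup u',\]
where $a$ is lower and $u,u'$ are upper. For every $c=(i,\alpha)\in\dom u$,
\begin{equation}\label{eq:agree}
p\rest m_i\text{ and }p'\rest m_i\text{ both force }u(c)=u'(c).
\end{equation}

\emph{Step 1: a condition between $p$ and $p'$.} Let $Z_a$ be the set of columns in $Z$ on which $a$ is non-empty. Recall that $|a|<\mu$. For $k\in Z_a$ choose distinct cells $c_k\notin\dom a$, with $c_k$ in the column $\bar k$ of height $\mu$ from Lemma \ref{L:memory}(iii). As $\bar k$ is not collapsing, $g(c_k)<\mu$. For $c=(i,\alpha)\in\dom u$ let $v(c)\in N_i$ be the name for
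\[
\begin{cases}
u(c)&\text{if the ordinal }\sup\set{g(c_k)}{k\in Z_a\cap m_i}\text{ is even,}\\
u'(c)&\text{if it is odd.}
\end{cases}
\]
This is a $\PP_{m_i}$-name, because $k\in m_i$ implies $\bar k\in m_i$. If $u(c)$ and $u'(c)$ are the same name, then so is $v(c)$. Hence $a\cup v\supseteq p_0$.

By Lemma \ref{L:orders}(i), and since $\PP$ preserves the regularity of $\mu$, there are $\beta_0<\mu$ and a condition $r\supseteq a\cup v$ which accepts or rejects $\xi$, has every $c_k$ in its domain, and forces $r(c_k)<\beta_0$ for all $k\in Z_a$. Write $r=a_1\cup v\cup w$, where $a_1$ is its lower part and $w$ consists of its new upper cells.

If $r$ rejects $\xi$, let $\tilde u=u$ and choose an even $\beta\in[\beta_0,\mu)$. If $r$ accepts $\xi$, let $\tilde u=u'$ and choose an odd $\beta\in[\beta_0,\mu)$. In both cases $r$ and $a\cup\tilde u$ decide $\xi$ in opposite ways.

\emph{Step 2: a change invisible to $\le_1$.} Let $a_2$ agree with $a_1$ except at the cells $c_k$, where $a_2(c_k)$ is the name for
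\[
\begin{cases}
a_1(c_k)&\text{if }a\rest\{k\}\in\dot G\text{ and }a_1(c_k)<\beta,\\
\beta&\text{otherwise.}
\end{cases}
\]
This is a $\PP_{m_{\bar k}}$-name, because $k\in m_{\bar k}$. The condition $a_1\rest m_{\bar k}=a_2\rest m_{\bar k}$ forces that the first case occurs. So $a_2\cup v\cup w$ is $\le_1$-equivalent to $r$. Since $a_2\supseteq a$, it contains $p_0$, and it decides $\xi$ as $r$ does.

\emph{Step 3: a change invisible to $\le_2$.} We claim that
\begin{equation}\label{eq:swap}
a_2\cup\tilde u\cup w\le_2a_2\cup v\cup w .
\end{equation}
Let $c=(i,\alpha)\in\dom u$, and let $G'$ be any $\PP$-generic filter which contains $(a_2\cup\tilde u)\rest(m_i\setminus Z)$. We must check that $v(c)^{G'}=\tilde u(c)^{G'}$. Let $g'$ be the generic function of $G'$. For $k\in Z_a\cap m_i$, the column $\bar k$ is in $m_i\setminus Z$, since its height is $\mu\ge\delta$. Hence $g'(c_k)=a_2(c_k)^{G'}\le\beta$.

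Suppose first that $a\rest\{k\}\notin G'$ for some $k\in Z_a\cap m_i$. Then $g'(c_k)=\beta$, so the supremum in the definition of $v(c)$ is $\beta$. By the parity of $\beta$, $v(c)^{G'}=\tilde u(c)^{G'}$.

Otherwise $(a\cup\tilde u)\rest m_i\in G'$ by Lemma \ref{L:orders}(ii). By (\ref{eq:agree}), the names $u(c)$ and $u'(c)$ have the same value, and $v(c)$ has this value too. This proves (\ref{eq:swap}).

By (\ref{eq:swap}), the condition $a_2\cup\tilde u\cup w$ decides $\xi$ as $r$ does. But it contains $a\cup\tilde u$, which decides $\xi$ in the opposite way. This is a contradiction.
\end{proof}

\begin{Cor}\label{Cor:return}
Suppose that one of the following holds:
\begin{enumerate}
\item[(a)] $\rho=\kappa$, $K=K_\mu$, and $F(\theta)\ge\kappa$ for some $\theta\in R\cap\delta$;
\item[(b)] $\rho=\nu^+$ for a singular limit point $\nu$ of $S$, $\cf^V\nu<\delta<\nu$, and $K=\emptyset$.
\end{enumerate}
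If $L\in V[G]$ is a $(\rho,\lambda)$-tree, then every branch of $L$ in $W_1$ belongs to $V[G]$.
\end{Cor}

\begin{proof}
Let $V'$ be as in Lemma \ref{L:closedquotient}. In case (a), $K$ contains $\kappa$ many columns of height $\theta$, so $2^\theta\ge\kappa$ in $V'$. In case (b), (\ref{eq:sing}) holds in $V$, and hence in $V'$. By Lemma \ref{L:branch}, every branch of $L$ in $W_3$ belongs to $W_2$. Now apply Lemma \ref{L:intersection}.
\end{proof}

\subsection{The super tree property at successors of regular cardinals}

We prove Theorem \ref{Th:main}(iv). Let $\mu\in E$ and $\kappa=\mu^*$. Choose $\theta\in R\cap\mu$ with $F(\theta)>\mu$, so that $F(\theta)\ge\kappa$. We use the notation of Section \ref{sec:return} with $\delta=\theta^*$ and $K=K_\mu$. Note that $|\PP_K|=\kappa$. Let $d\in V[G]$ be a thin list on $\Pw_\kappa(\lambda)$, and let $L$ be the tree of its levels.

\subsubsection{Lifting an embedding}

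Choose a cardinal $\Lambda=\Lambda^\kappa\ge\lambda$ with $\PP\in H(\Lambda)$. Let $j:V\to M$ be as in Fact \ref{F:sc}(ii), with $j(h_\mu)(\kappa)=\Lambda$. Memories, alphabets and forcings for columns in $j(I)$ are computed in $M$.

The columns in $J=j(I_{<\kappa})$ have height at most $\mu$. For $i\in I_{<\kappa}$, the sets $m_i$ and $N_i$ have size $<\kappa$, and so does every lower condition. It follows that $Y=j''I_{<\kappa}\in M$ is closed, and that $j$ maps $\PP_{I_{<\kappa}}$ isomorphically onto $\PP_Y$. The columns in $K$ are fixed by $j$, and we identify each condition in $\PP_K$ with its image. Split the remaining columns of $J$ into
\[Y_1=\set{(\mu,\xi)}{\kappa\le\xi<j(\kappa)}\quad\text{and}\quad Y_0=J\setminus(Y\cup Y_1).\]

A column in $Y_0$ either has height $<\mu$, or has the form $(\mu,\xi)$ with $\xi\ge j(\kappa)$. In the second case its alphabet has size $<\kappa$ by (\ref{eq:small}). Therefore $\B=\T_{Y_0}$ is a standard product in the sense of $V$, with heights $<\kappa$.

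As $\mu\in j(E)$, every column in $Y_1$ has $K$ in its memory, and the memory of $i^*=(\mu,\kappa)$ is exactly $K$. Let $\Q=\T^K_{Y_1}$. By Lemma \ref{L:mix}, $\Q$ is $\mu$-closed in $M[G_K]$, and its factor at $i^*$ is equivalent to $\Col(\mu,\Lambda)$. The model $M[G_K]$ is closed under $\Lambda$-sequences in $V[G_K]$, so $\Q$ is $\mu$-closed in $V[G_K]$ too.

Let $B\times Q$ be $\B\times\Q$-generic over $W_3$.

\begin{lemma}\label{L:lift}
In a further generic extension, $j$ lifts to $j:V[G]\to M[G^*]$, where $G^*_J\in W_1[B][Q]$.
\end{lemma}

\begin{proof}
Apply Fact \ref{F:absorb} in $M[G_K]$ to $\UU$ and the factor of $\Q$ at $i^*$. It rearranges $U\times Q$ into a filter $Q'$ which is $\Q$-generic over $V[G_{<\kappa}][B]$, in such a way that $U$ is added by the factor of $Q'$ at $i^*$. By (\ref{eq:factor}) and Lemma \ref{L:orders}(i) in $M$, the filters $j''G_{<\kappa}$, $Q'$ and $B$ induce a filter $G^*_J\supseteq j''G_{<\kappa}$ which is $\PP_J$-generic over $M$.

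Let $K^+=K\cup\{i^*\}$. The forcing $\PP_{K^+}$ is equivalent to $\PP_K*\T^K_{\{i^*\}}$. So there is in $M$ a $\PP_{K^+}$-name $\dot U$ for a $\UU$-generic filter, whose value under $G^*_J$ is $U$.

We now define a master condition $p^*\in M$, using that $j\rest\PP\in M$. Its domain is
\[\Delta=\bigcup\set{\dom j(u)}{u\in\T_{I_{\ge\kappa}}}.\]
This is a union of at most $\Lambda<j(\kappa)$ Easton sets of cells of height $\ge j(\kappa)$, so it is Easton in $M$. Let $c=(i,\alpha)\in\Delta$. By Lemma \ref{L:memory}(ii) in $M$, $K^+\sub m_i$. Let $p^*(c)\in N_i$ be the name for
\[\text{the value of }j(u)(c),\text{ where }u\in\dot U\text{ and }c\in\dom j(u).\]
Such a $u$ is forced to exist, by density. The value does not depend on $u$. Indeed, for two elements $u,u'$ of the filter, some $r$ in the generic for $\PP_K$ forces that $u$ and $u'$ agree on all common cells. By elementarity $j(r)=r$ forces the same about $j(u)$ and $j(u')$.

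As $p^*\rest J$ is empty, there is a $j(\PP)$-generic filter $G^*\supseteq G^*_J$ which contains $p^*$. By Lemma \ref{L:orders}(ii), $j(u)\in G^*$ for all $u\in U$. Every element of $G$ is extended by some $a\cup u$ with $a\in G_{<\kappa}$ and $u\in U$. So $j''G\sub G^*$, and $j$ lifts.
\end{proof}

\subsubsection{The branch argument}

Put
\[b=\set{\alpha<\lambda}{j(\alpha)\in j(d)_{j''\lambda}}.\]
For $x\in\Pw_\kappa(\lambda)^V$ we have $j(x)=j''x$ and $j(d)_{j''\lambda}\cap j(x)\in j(L_x)=j''L_x$. So $b$ is a branch of $L$. It belongs to $M[G^*]$, and $\lambda<j(\kappa)$. By Lemma \ref{L:sequence} in $M$, it belongs to $M[G^*_J]\sub W_1[B][Q]$.

\begin{Claim}
$b\in V[G]$.
\end{Claim}

\begin{proof}
By (\ref{eq:models}), $W_3[B]=V[G_K][U][T]$, where $T=T'\times B$ is generic for a standard product. Let $V'=V[G_K][U][T_{\ge\delta}]$. By Lemma \ref{L:product}(i), $W_3[B]$ is a $\delta$-cc extension of $V'$, and $V'$ has the same sequences of ordinals of length $<\delta$ as $V[G_K]$. Hence $\Q$ is $\delta$-closed in $V'$. Moreover $2^\theta\ge\kappa$ in $V'$. Lemma \ref{L:branch}(a) gives $b\in W_3[B]$, and Fact \ref{F:mutual} then gives $b\in W_1[B]$.

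The square of $\B$ is a standard product with heights $<\kappa$, so it is $\kappa$-cc in $W_1$. By Fact \ref{F:square}, $b\in W_1$. Finally, $b\in V[G]$ by Corollary \ref{Cor:return}(a).
\end{proof}

Now $j(b)\cap j''\lambda=j(d)_{j''\lambda}$, and $j''\lambda\in j(C)$ for every club $C\sub\Pw_\kappa(\lambda)$ in $V[G]$. By elementarity, $b$ is an ineffable branch of $d$. This proves Theorem \ref{Th:main}(iv).

\subsection{The super tree property at successors of singular cardinals}

It remains to prove Theorem \ref{Th:main}(v). Fix a singular limit point $\nu$ of $S$ and $\lambda\ge\nu^+$. Put $\tau=\cf^V\nu$ and $D=\Pw_{\nu^+}(\lambda)^V$. In the next three lemmas, $V[T]$ is a generic extension by an arbitrary standard product $\T_X$.

\subsubsection{Lifting an embedding}

\begin{lemma}\label{L:lift2}
Let $\mu\in S$, $\tau<\mu<\nu$, $\kappa=\mu^*$, and $\Lambda\ge\kappa$. There are a standard product $\B$ with heights $<\mu$, and a forcing $\Q$ which is $\mu$-closed in $V[T_{\ge\mu}]$, such that the following hold in every extension $V[T][B][Q]$ by $\B\times\Q$.
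\begin{enumerate}
\item[(i)] There is an elementary embedding $j$ of $V[T]$ into a transitive class $M$, with critical point $\kappa$, $j(\kappa)>\Lambda$ and $j''\Lambda\in j(\Pw_\kappa(\Lambda)^V)$.
\item[(ii)] Every set of fewer than $\mu$ elements of $V[T]$ is contained in a set in $V[T]$ of size $<\mu$.
\item[(iii)] Every branch of a $(\nu^+,\lambda)$-tree from $V[T]$ belongs to $V[T]$.
\end{enumerate}
\end{lemma}

\begin{proof}
By indestructibility, $\kappa$ is supercompact in $V_0=V[T_{\ge\kappa}]$, and this model has the same sequences of ordinals of length $<\kappa$ as $V$. Let $j:V_0\to M_0$ witness in $V_0$ that $\kappa$ is $\Lambda'$-supercompact for some $\Lambda'\ge\Lambda+|X|$.

The forcing $j(\T_{X_{<\kappa}})$ is an Easton product of columns of height $\le\mu$. The embedding $j$ maps $\T_{X_{<\kappa}}$ isomorphically onto its factor on $j''X_{<\kappa}$. Let $\B$ be the product of the other columns of height $<\mu$, and let $\Q$ be the product of the other columns of height $\mu$. Then $j$ lifts to $V[T]$ in $V[T][B][Q]$, which gives (i). The forcing $\Q$ is $\mu$-closed in $V_0$, and hence in $V[T_{\ge\mu}]$.

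A column of $\B$ of height $\theta$ has an alphabet of size $<\theta^*\le\mu$. Up to isomorphism, $\B$ is determined by the number of its columns of each height and each size of alphabet. This is a sequence of at most $\mu$ ordinals, so it lies in $V$. The conditions have size $<\mu$, and therefore $\B$ is isomorphic in $V_0$ to a standard product.

By Lemma \ref{L:product}(i), $V[T][B]$ is a $\mu$-cc extension both of $V[T]$ and of $V[T_{\ge\mu}]$. In the latter model (\ref{eq:sing}) holds with $\delta=\mu$. So (ii) follows from Fact \ref{F:Easton}(i), and (iii) follows from Lemmas \ref{L:branch}(b) and \ref{L:wide}.
\end{proof}

\subsubsection{The branch argument}

Let $L=\seq{L_x}{x\in D}$ be a $(\nu^+,\lambda)$-tree. A \emph{$\chi$-promise} is a pair $(x,s)$ with $x\in D$, $s\sub L_x$ and $|s|\le\chi$. A family of subsets of $\lambda$ \emph{meets} $(x,s)$ if it has an element $t$ with $t\cap x\in s$. A set $P$ of promises is \emph{large} if for every $x_0\in D$ and every family $\BB$ of fewer than $\nu$ branches of $L$, there is $(x,s)\in P$ with $x\supseteq x_0$ which $\BB$ does not meet.

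\begin{lemma}\label{L:compact}
Let $\chi\in S$ with $\tau<\chi<\nu$. In $V[T]$, let $L$ be a $(\nu^+,\lambda)$-tree and let $P$ be a large set of $\chi$-promises. Then there is $P'\sub P$ of size $<\chi^{**}$ such that no family of at most $\chi$ subsets of $\lambda$ meets all elements of $P'$.
\end{lemma}

\begin{proof}
Suppose not. Take $j:V[T]\to M$ from Lemma \ref{L:lift2} with $\mu=\chi^*$ and $\Lambda\ge|P|$. In $M$, the set $j''P$ is a subset of $j(P)$ of size $<j(\chi^{**})$. By elementarity, some family $\set{t_\eta}{\eta<\chi}$ meets $j((x,s))=(j(x),j''s)$ for all $(x,s)\in P$. Put
\[b_\eta=\set{\alpha<\lambda}{j(\alpha)\in t_\eta}\quad\text{and}\quad D_\eta=\set{x\in D}{t_\eta\cap j(x)\in j''L_x}.\]
If $t\in L_x$ and $t_\eta\cap j(x)=j(t)$, then $t=b_\eta\cap x$. So if $D_\eta$ is cofinal in $D$, then $b_\eta$ is a branch of $L$, and $b_\eta\in V[T]$ by Lemma \ref{L:lift2}(iii). If $D_\eta$ is not cofinal, choose $x_\eta\in D$ with no superset in $D_\eta$.

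By Lemma \ref{L:lift2}(ii), there is in $V[T]$ a family $\BB$ of fewer than $\mu$ branches which contains $b_\eta$ for all $\eta$ of the first kind. For the same reason there is $\bar x\in D$ which contains $x_\eta$ for all $\eta$ of the second kind. As $P$ is large, there is $(x,s)\in P$ with $x\supseteq\bar x$ which $\BB$ does not meet. For some $\eta$ and some $t\in s$ we have $t_\eta\cap j(x)=j(t)$. Then $x\in D_\eta$, so $\eta$ is of the first kind. Thus $b_\eta\in\BB$ and $b_\eta\cap x=t\in s$, a contradiction.
\end{proof}

\begin{lemma}\label{L:singular}
In $V[T]$, let $L$ be a $(\nu^+,\lambda)$-tree and let $\seq{d_z}{z\in D}$ satisfy $d_z\in L_z$. Then $L$ has a branch $b$ such that $\set{z\in D}{d_z=b\cap z}$ is stationary in $\Pw_{\nu^+}(\lambda)$.
\end{lemma}

\begin{proof}
Suppose there is no such branch. Fix in $V$ a sequence $\seq{\nu_\xi}{\xi<\tau}$ of elements of $S\cap(\tau,\nu)$ which is cofinal in $\nu$. In $V[T]$ write $L_x=\bigcup_{\xi<\tau}L^\xi_x$ with $|L^\xi_x|\le\nu_\xi$. Apply Lemma \ref{L:lift2} with $\mu=\nu_0$ and $\Lambda=|D|^V$, and put $W=V[T][B]$. Note that $W$ is again an extension of $V$ by a standard product.

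In $W[Q]$ let $z^*=\bigcup_{x\in D}j(x)$. Let $\pi\in V$ map $\Lambda$ onto $D$. Then $\bigcup\pi''a\in D$ for all $a\in\Pw_{\mu^*}(\Lambda)^V$. Applying the image of this statement under $j$ to $j''\Lambda$, we get $z^*\in j(D)$. Since $D$ is cofinal, $z^*$ is closed under $j(f)$ for every $f:[\lambda]^{<\omega}\to\Pw_{\nu^+}(\lambda)$ in $V[T]$. So $z^*\in j(C)$ for every club $C\in V[T]$.

Put $t^*=j(d)_{z^*}$. As $\tau$ is below the critical point,
\begin{equation}\label{eq:node}
t^*\cap j(x)\in j(L_x)=\bigcup_{\xi<\tau}j(L^\xi_x)\quad\text{for all }x\in D.
\end{equation}
By Lemma \ref{L:lift2}(ii), any $\tau$ elements of $D$ have an upper bound in $D$. So there is $\zeta<\tau$ such that $t^*\cap j(x)\in j(L^\zeta_x)$ for cofinally many $x\in D$. From now on we work in $W$, and we restrict $\Q$ to the conditions below one which forces this for a fixed $\zeta$.

For $q\in\Q$, let $P_q$ be the set of all $(x,s)\in V[T]$ such that $x\in D$, $s\sub L^\zeta_x$, and some extension of $q$ forces $t^*\cap j(x)\in j(s)$.

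We claim that $P_q$ is large in $W$. Let $x_0\in D$, and let $\BB\in W$ be a family of fewer than $\nu$ branches. These branches are in $V[T]$ and $\B$ is $\mu$-cc, so after enlarging $\BB$ we may assume that $\BB\in V[T]$. By our assumption there is a club $C\in V[T]$ such that $d_z\ne b\cap z$ for all $z\in C\cap D$ and $b\in\BB$. Take $Q$ with $q\in Q$. Since $z^*\in j(C\cap D)$, we have $t^*\ne b\cap z^*$ for all $b\in j(\BB)$.

Choose $x_1\supseteq x_0$ in $D$ on which the elements of $\BB$ are pairwise different. At most one element of $j(\BB)$ agrees with $t^*$ on $j(x_1)$. If there is one, it differs from $t^*$ on $j(x_2)$ for some $x_2\in D$, by the definition of $z^*$. So we can find $x\supseteq x_1$ in $D$ such that $t^*\cap j(x)\in j(L_x^\zeta)$ and no element of $j(\BB)$ agrees with $t^*$ on $j(x)$. Let $s=L^\zeta_x\setminus\set{b\cap x}{b\in\BB}$. Then $t^*\cap j(x)\in j(s)$, so $(x,s)\in P_q$, and $\BB$ does not meet $(x,s)$. This proves the claim.

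For $q\in\Q$ and $\xi<\tau$, apply Lemma \ref{L:compact} in $W$ to $P_q$ and $\chi=\max(\nu_\xi,\nu_\zeta)$. We get $P_{q,\xi}\sub P_q$ of size $<\chi_\xi=\chi^{**}$ such that no family of at most $\nu_\xi$ sets meets all its elements. For each $(x,s)\in P_{q,\xi}$ choose an extension of $q$ which forces $t^*\cap j(x)\in j(s)$, and let $\Phi_\xi(q)$ be the set of these extensions. Lemma \ref{L:diag}, with $V'=V[T_{\ge\mu}]$ and $\delta=\mu$, gives a set $\Gamma$ of at most $\nu$ conditions. Choose $z\in D$ such that $x\sub z$ whenever $(x,s)\in P_{q,\xi}$, $q\in\Gamma$ and $\xi<\tau$. Put
\[O_\xi=\set{q\in\Q}{q\Vdash_\Q t^*\cap j(z)\notin j(L^\xi_z)}.\]

Let $q\in\Gamma$ and $\xi<\tau$. There is $(x,s)\in P_{q,\xi}$ which $L^\xi_z$ does not meet. By elementarity, no $t\in j(L^\xi_z)$ satisfies $t\cap j(x)\in j(s)$. So the element of $\Phi_\xi(q)$ chosen for $(x,s)$ belongs to $O_\xi$. By Lemma \ref{L:diag}, some condition lies in every $O_\xi$. This contradicts (\ref{eq:node}) at $z$.
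\end{proof}

\begin{proof}[Proof of Theorem \ref{Th:main}(v)]
The singular cardinals $\nu\le\Omega$ of $V[G]$ are the singular limit points of $S$. Let $d\in V[G]$ be a thin list on $\Pw_{\nu^+}(\lambda)$, and let $L=\seq{L_x}{x\in D}$ be the tree of its levels. We use the notation of Section \ref{sec:return} with $K=\emptyset$ and $\delta=\mu\in S\cap(\tau,\nu)$. Then $W_3=V[T]$ for a $\T_I$-generic $T$, and $W_1=V[T_{\ge\kappa}][G_{<\kappa}]$.

By Lemma \ref{L:singular}, $L$ has a branch $b\in W_3$ such that $\set{z\in D}{d_z=b\cap z}$ is stationary in $W_3$. The model $W_3$ is a $\kappa$-cc extension of $V[T_{\ge\kappa}]$, and hence of the intermediate model $W_1$. As $\kappa<\nu$, Lemma \ref{L:wide} gives $b\in W_1$. By Corollary \ref{Cor:return}(b), $b\in V[G]$.

For every $f:[\lambda]^{<\omega}\to\Pw_{\nu^+}(\lambda)$ in $V[G]$, there is $z\in D$ closed under $f$ with $d_z=b\cap z$. So $b$ is an ineffable branch of $d$ in $V[G]$. This completes the proof of Theorem \ref{Th:main}.
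\end{proof}

\section{Open questions}\label{sec:open}

We end with two questions which our construction does not settle. The covering in Lemma \ref{L:product}(ii) is used throughout, and it prevents a failure of $\SCH$.

\begin{que}
Which continuum functions on \emph{all} infinite cardinals, with $\SCH$ allowed to fail, are consistent with the tree property at every $\mu^+$ such that $\mu^{<\mu}>\mu$?
\end{que}

In Theorem \ref{Th:main} the pattern at successors of regular cardinals is prescribed, while $\ITP$ holds at the successor of every singular cardinal $\nu\le\Omega$.

\begin{que}
Given $F$ and $E$, can one also prescribe the set of singular cardinals at whose successors the tree property fails?
\end{que}

\end{document}
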